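\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\p}{\partial}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathsf d}
\newcommand{\sa}{\mathsf a}
\newcommand{\sm}{\mathsf m}
\newcommand{\sn}{\mathsf n}
\newcommand{\sU}{\mathsf U}
\newcommand{\sB}{\mathsf B}
\newcommand{\sL}{\mathsf L}
\newcommand{\sP}{\mathsf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\om}{\omega}
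\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Local existence and uniqueness in Sobolev spaces for the three-dimensional MHD boundary layer equations by energy method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the three-dimensional MHD boundary layer equations with equal viscosity and resistivity. Let $u$ and $b$ be the tangential velocity and magnetic field, and let $y$ be the normal variable. In dimension two, Sobolev well-posedness for $b\neq0$ is due to [Liu, Xie, Yang, Comm. Pure Appl. Math., 72, 63--121 (2019)]. In dimension three, general data were treated in the Gevrey class $3/2$ by [Li, Yang, SIAM J. Math. Anal., 53, 3236--3264 (2021)]. Our main result is local existence and uniqueness in Sobolev spaces in dimension three under the open condition $|b\wedge\p_yu|>|b\wedge\p_yb|$, with a weighted lower bound at infinity. The data need not be small or symmetric, and secondary flow is allowed. The proof combines the cancellation between a transported scalar and the velocity, known from the inhomogeneous Prandtl equations, with a hypoelliptic estimate. We also show that the condition is sharp up to the case of equality: at a shear flow with non-vanishing field, the opposite strict inequality at one point makes the linearized equations ill-posed.
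\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the three-dimensional MHD boundary layer system in $\Omega:=\{(x,y)\in\T^2\times\R^+\}$:
\begin{equation}\label{MHD}
\left\{\begin{aligned}
&\p_tu+(u\cdot\nabla+v\p_y)u-(b\cdot\nabla+g\p_y)b-\p_y^2u=0,\\
&\p_tb+(u\cdot\nabla+v\p_y)b-(b\cdot\nabla+g\p_y)u-\p_y^2b=0,\\
&\nabla\cdot u+\p_yv=0,\qquad\nabla\cdot b+\p_yg=0,\\
&(u,v,\p_yb,g)|_{y=0}=0,\qquad\lim_{y\to+\infty}(u,b)=(u_\infty,b_\infty),\\
&(u,b)|_{t=0}=(u_0,b_0).
\end{aligned}\right.
\end{equation}
Here $\nabla=\nabla_x$. The vectors $u,b\in\R^2$ are the tangential parts of the velocity and the magnetic field, and $v,g$ are their normal parts. The outer state $(u_\infty,b_\infty)$ is constant, so there is no pressure gradient. The system describes the layer at a no-slip, perfectly conducting wall; see \cite{GP,LXY1} for its derivation. The functions $v$ and $g$ each cost one tangential derivative, and there is no tangential diffusion. We first recall how this loss has been handled.

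\medskip
\textbf{(I) Known results for the Prandtl equations}

For $b=0$, \eqref{MHD} is the Prandtl system. In dimension two, Oleinik \cite{OS} solved it for monotone data with the Crocco transformation. Energy proofs were found by Alexandre, Wang, Xu and Yang \cite{AWXY} and by Masmoudi and Wong \cite{MW}. Gao, Peng and Yao \cite{GPY} extended the energy method to a variable density $\varrho$. They observed that the top derivative of $v$ drops out of the equation for
\begin{equation}\label{GPY}
\p_x^6\varrho-\frac{\p_y\varrho}{\p_yu}\,\p_x^6u ,
\end{equation}
and this is the starting point of the present work. Without monotonicity, the linearized equations can be ill-posed in Sobolev spaces \cite{GD}, while the problem is well-posed in the Gevrey class $2$ \cite{DG,LMY}.

In dimension three, monotonicity is not enough. Liu, Wang and Yang \cite{LWY1} proved linear ill-posedness at shear flows whose direction turns with $y$, that is, in the presence of secondary flow. Their existence theorem \cite{LWY2} concerns flows whose direction does not depend on $y$.

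\medskip
\textbf{(II) Known results for the MHD boundary layer equations}

In dimension two, Liu, Xie and Yang \cite{LXY1} proved Sobolev well-posedness when $b_0$ does not vanish; see \cite{GP} for the linear theory. Ill-posedness returns if the field is sufficiently degenerate at a critical point of the velocity \cite{LXY2}. Li and Yang \cite{LY} proved well-posedness in the Gevrey class $3/2$, in dimensions two and three, with no structural assumption.

In dimension three, Zhang and Wu \cite{ZW} recently proved linear ill-posedness when both components of the field have a double zero at a point where the velocity shear turns. They also describe two positive results. Chen, Li and Yang solved the linearized system with analyticity in only one tangential variable, and Wu \cite{Wu} obtained a Sobolev well-posedness theorem for the nonlinear system. We know these two works only through \cite{ZW}, and so cannot compare hypotheses with \cite{Wu}. Theorem \ref{thm2} below shows that a non-vanishing field does not by itself give Sobolev estimates in dimension three.

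\medskip
We are not aware of an existence theorem in finite regularity for an open set of three-dimensional data. \textit{The aim of this paper is to prove such a theorem for \eqref{MHD}, under a pointwise condition which is optimal up to the case of equality.}

\medskip
\textbf{Definitions.} We write $w=(u,b)$, $w_\infty=(u_\infty,b_\infty)$ and $a\wedge a'=a_1a_2'-a_2a_1'$. Subscripts $t,y$ denote derivatives, and repeated tangential indices are summed. Fix a smooth non-increasing weight $\om(y)$ with $\om=1$ for $y\le1$ and $\om=e^{-y}$ for $y\ge2$. On $\Omega$ or on $(0,T)\times\Omega$, set
\[
\|f\|_{H^j_\om}:=\|\om^{-1/2}f\|_{H^j},\qquad\|f\|_{W^{j,\infty}_\om}:=\|\om^{-1}f\|_{W^{j,\infty}},\qquad L^2_\om:=H^0_\om .
\]
The energy norm, which includes time derivatives, is
\[
\|f\|_{\cX^m}:=\|f\|_{H^m_\om((0,T)\times\Omega)}+\|f_y\|_{H^m_\om((0,T)\times\Omega)}.
\]
The equations determine $w^{[j]}=\p_t^jw|_{t=0}$ from $w_0$. We call $w_0$ \emph{compatible to order $m$} if $u^{[j]}=\p_yb^{[j]}=0$ on $\{y=0\}$ for $0\le j\le m$.

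\begin{theo}[Well-posedness in dimension three]\label{thm1}
Let $m\ge14$ and $c_0>0$. Assume that $w_0-w_\infty\in W^{3m+2,\infty}_\om(\Omega)$, that $w_0$ is compatible to order $m$, and that
\begin{equation}\label{cond}
|b_0\wedge\p_yu_0|-|b_0\wedge\p_yb_0|\ge2c_0\,\om\qquad\text{in }\Omega .
\end{equation}
Then there is $T>0$, depending only on $m$, $c_0$, $w_\infty$ and the norm of $w_0-w_\infty$, such that \eqref{MHD} has a classical solution on $[0,T]$ with
\[
w-w_\infty\in\cX^m\cap W^{10,\infty}_\om,\qquad|b\wedge\p_yu|-|b\wedge\p_yb|\ge c_0\,\om .
\]
If $\tilde w$ is a solution with arbitrary initial value and $\tilde w-w_\infty\in\cX^m$, then
\begin{equation}\label{stab}
\|w-\tilde w\|_{\cX^0}\le C\|w_0-\tilde w(0)\|_{H^2_\om(\Omega)},
\end{equation}
where $C$ depends on the same quantities and on $\|\tilde w-w_\infty\|_{\cX^m}$. In particular, the solution is unique.
\end{theo}

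\begin{rema}
Take $b_0=(\beta,0)$ with a constant $\beta\ne0$, and $u_0=(h(y),\tanh(y/2))$ with $0\ne h\in C_c^\infty(0,\infty)$. These data satisfy the assumptions. So do all their perturbations in $C_c^\infty(\T^2\times(0,\infty))$ which are small in $C^1$. For $\beta=0$ the same velocity is linearly ill-posed by \cite{LWY1}. Thus an arbitrarily weak field removes the ill-posedness caused by secondary flow.
\end{rema}

\begin{rema}
For $b\equiv(1,0)$ and $u=(0,u_2(t,x_2,y))$, \eqref{MHD} is the two-dimensional Prandtl system and \eqref{cond} is Oleinik's condition. The numbers of derivatives are not optimized. The index $3m+2$, which also appears in \cite{LXY1}, comes from a Taylor expansion at $t=0$.
\end{rema}

The second result concerns shear flows $W=(U,B)(t,y)$, for which \eqref{MHD} reduces to the heat equation.

\begin{theo}[Sharpness of the condition]\label{thm2}
Let $W$ be a shear flow with $W-w_\infty\in W^{j,\infty}_\om((0,1)\times\Omega)$ for all $j$, and with $\inf_y|B(0,y)|>0$. Assume that $|B\wedge U_y|<|B\wedge B_y|$ at some point $(0,y_*)$. Then there are $c,T>0$, an unbounded set of $k\in\mathbb Z^2$, and solutions $e^{ik\cdot x}w_k(t,y)$ of the linearization of \eqref{MHD} at $W$ with the following properties. The initial value $w_k(0)$ vanishes near $y=0$, satisfies $|\p_y^jw_k(0,y)|\le C_j|k|^{j/3}\om(y)$ for all $j$, and
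\[
1+\sup_{0\le s\le t}\|w_k(s)\|_{L^2_\om}\ge c|k|^{-3}e^{c|k|^{2/3}t}\qquad(0\le t\le T).
\]
Hence the linearized equations satisfy no estimate with a finite loss of derivatives on any interval $[0,t]$.
\end{theo}

\begin{rema}
The growing mode is a tearing mode \cite{FKR,Po}. Chen and Morrison \cite{CM} found by formal asymptotics that this mode disappears when the flow shear exceeds the magnetic shear at the null plane. Condition \eqref{cond} is that inequality for the wave vector orthogonal to $b$.
\end{rema}

\begin{rema}
We do not treat the case of equality, non-constant outer flows, or unequal viscosity and resistivity. Theorem \ref{thm2} is a statement about the linearized equations only.
\end{rema}

Section \ref{s2} describes the method. Section \ref{s3} proves the main linear estimate, and Section \ref{s4} deduces Theorem \ref{thm1} from it. Section \ref{s5} proves Theorem \ref{thm2}. Elementary inequalities are collected in Appendix \ref{app}.

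\section{Difficulties and outline of the approach}\label{s2}

For $W=(U,B)$ and $w=(u,b)$, put $v=-\int_0^y\nabla\cdot u$, $g=-\int_0^y\nabla\cdot b$ and
\[
\cA(W)w:=\big(U\cdot\nabla u-B\cdot\nabla b+vU_y-gB_y,\ \ U\cdot\nabla b-B\cdot\nabla u+vB_y-gU_y\big).
\]
Then \eqref{MHD} reads $w_t+\cA(w)w-w_{yy}=0$. We need an estimate without loss of derivatives for
\[
\cP:=\p_t+\cA(W)-\p_y^2 .
\]
We use the notation $L:=\p_t+U\cdot\nabla-\p_y^2$ and $\cB:=B\cdot\nabla$.

\subsection{The well-posedness result}

The first difficulty is to cancel $v$ and $g$. In \eqref{GPY} one divides by $\p_yu$, and in \cite{LXY1} by $b$. At frequency $k$ these become $k\cdot U_y$ and $k\cdot B$. In dimension three, at every point, each of them vanishes for some direction of $k$. However, the cancellation \eqref{GPY} is symmetric in the density and the velocity, so one may divide by $\p_y\varrho$ instead. We therefore add an artificial diffusing density with unit vertical gradient. Its perturbation $\xi$ solves $L\xi=-v$, and the analogues of \eqref{GPY} are
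\begin{equation}\label{good}
p:=u-U_y\xi,\qquad q:=b-B_y\xi,\qquad r:=g+\cB\xi .
\end{equation}
Functions like $\xi$, $p$ and $q$ are also used in the Gevrey theory \cite{DG,LMY,LY}. Up to lower order terms,
\begin{equation}\label{formal}
Lp-\cB q=B_yr,\qquad Lq-\cB p=U_yr,\qquad L\xi_y=\nabla\cdot p,\qquad Lr=-2B_y\cdot\nabla\xi_y .
\end{equation}
In the unknowns $(p,q,|k|^{-1/3}\xi_y,|k|^{-2/3}r)$ the right sides have size $|k|^{2/3}$.

The second difficulty is to remove this remaining loss. Where $k\cdot B\ne0$ we use $\cB p+U_yr$ and $\cB q+B_yr$, which correspond to the unknowns of \cite{LXY1,LY}. Where $k\cdot B$ is small, \eqref{cond} says that the three speeds $k\cdot U$ and $k\cdot(U\pm B)$ are monotone in $y$ \emph{in the same sense}. The three transport--diffusion operators are then hypoelliptic \cite{Ho}, and one bounded Fourier multiplier produces a damping $K|k|^{2/3}$ for all of them, with $K$ as large as we please. The multiplier is a ghost weight \cite{Al} of the kind used for Couette flow \cite{BVW}. It is nonlocal in $y$, so at the wall we obtain only a fixed $K$. There $B_y$ vanishes, and the coupling in \eqref{formal} can be made small by rescaling.

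The third difficulty is that the shear decays as $y\to\infty$, whereas $g$ does not. We replace $|k|$ by the effective frequency $\om(y)|k|$. We also use the identity
\begin{equation}\label{infty}
(\p_t+u_\infty\cdot\nabla)g=b_\infty\cdot\nabla v\qquad\text{at }y=\infty,
\end{equation}
which holds for solutions of \eqref{MHD}, and we choose an iteration that preserves it.

\subsection{The ill-posedness result}

If the inequality is reversed, \eqref{formal} has a growing mode in a layer of width $|k|^{-1/3}$. We construct it by shooting. A cone argument then shows that the growth lasts for a time independent of $k$.

\section{A priori estimate of the approximated linear equations}\label{s3}

For $N\ge1$ let $\sa(k):=\min(|k|,N)$. Let $\dd$ be the Fourier multiplier $i\sa(k)k/|k|$, with value $0$ at $k=0$. \emph{In this section $\nabla$ is replaced by $\dd$} in $v$, $g$, $\cA$, $\cP$, $L$ and $\cB$. The defect in \eqref{infty} is
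\[
\Gamma w:=\big((\p_t+u_\infty\cdot\dd)g-b_\infty\cdot\dd v\big)\big|_{y=\infty}.
\]
The real background $W$ is not required to solve any equation. We assume only that
\begin{equation}\label{adm}
\|W-w_\infty\|_{W^{10,\infty}_\om((0,T)\times\Omega)}\le M,\qquad B_y|_{y=0}=0,\qquad|B\wedge U_y|-|B\wedge B_y|\ge c_0\om .
\end{equation}
For $\gamma\ge1$, let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ be the $L^2$ norm and inner product in all variables, with the measure $e^{-2\gamma t}dt$ on $(0,T)$. Put $\|f\|_1:=\|f\|+\|f_y\|$. Let $\mathcal D$ be the space of $w$ such that $w,w_t,w_y,w_{yy}\in L^2_\om$, $w|_{t=0}=0$ and $(u,b_y)|_{y=0}=0$.

\begin{prop}\label{main}
There is $T_1=T_1(M,c_0,w_\infty)>0$ such that the following holds under \eqref{adm} with $T\le T_1$. For each $\ve>0$ there is $\gamma_0=\gamma_0(\ve,M,c_0,w_\infty)$ such that
\begin{equation}\label{LE}
\|\om^{-1/2}w\|_1\le\ve\big(\|\om^{-1/2}\cP w\|+\|\Gamma w\|\big)
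\end{equation}
for all $\gamma\ge\gamma_0$, $N\ge1$ and $w\in\mathcal D$.
\end{prop}

For fixed $N$ both sides are continuous on $\mathcal D$. By odd and even reflection, translation in time and mollification, we may assume that $w$ is smooth and vanishes for small $t$ and large $y$. Constants $C$ never depend on $N$, $T$ or $\gamma$, and $\gamma$ is always large. We write $O(f)$ for a term of norm at most $C\|f\|$.

For $0<\om_0\le1$ define the multipliers
\[
\Lambda_{\om_0}:=(1+\om_0\sa)^{1/3},\qquad\Lambda:=\Lambda_{\om(y)},\qquad J:=(1+\sa)^{-1}=\Lambda_1^{-3}.
\]
They satisfy $\om\Lambda^{-3}\le J\le\Lambda^{-3}$ and $|\p_y^j\Lambda^s|\le C\Lambda^s$. Orders of operators are counted in powers of $\Lambda_{\om_0}$, and commutators are estimated by Lemma \ref{comm}. In particular, $\om_0\dd$ has order $3$, and $[\dd,c]$ has order $0$ for a function $c$.

\subsection{Equations for the good unknowns}

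Write $\cP w=F=(F_1,F_2)$. Let $\xi$ be the solution of
\[
L\xi=-v,\qquad\xi|_{y=0}=0,\qquad\xi|_{t=0}=0,\qquad\om^{1/2}\xi\in L^2 .
\]
Since $\dd$ is bounded, this is a bounded perturbation of the heat equation, and $\xi$ is regular enough for the computations below. With $p,q,r$ as in \eqref{good}, set
\begin{gather*}
P:=\om^{-1/2}p,\qquad Q:=\om^{-1/2}q,\qquad X:=\om^{1/2}\xi_y,\qquad R:=\om^{1/2}r,\\
\cN:=\|(P,Q)\|_1+\|X\|+\|\Lambda^{-3}R\|_1,\qquad\cR:=\cN+\|\om^{-1/2}F\|+\|\Gamma w\| .
\end{gather*}
By \eqref{hardy},
\begin{equation}\label{back}
\|\om^{1/2}\xi\|\le C\|X\|,\qquad\|\om^{-1/2}w\|_1\le C\cN .
\end{equation}
Put $\tilde U:=U_y/\om$ and $\tilde B:=B_y/\om$. The symbol $L_*$ stands for any operator $L+a_1(y)\p_y+a_0(y)$ whose coefficients are bounded with all derivatives and vanish for $y\le1$.

\begin{lemm}\label{l-good}
We have $P=R=0$ and $Q_y=X_y=0$ on $\{y=0\}$, and
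\begin{equation}\label{sys}
\left\{\begin{aligned}
&L_*P-\cB Q=\tilde BR+f_1,&&\quad L_*Q-\cB P=\tilde UR+f_2,\\
&L_*X=\om\,\dd\cdot P+f_3,&&\quad L_*R=-2B_y\cdot\dd X+f_4,
\end{aligned}\right.
\end{equation}
\begin{equation}\label{constr}
\cB X=\om\,\dd\cdot Q+f_5 .
\end{equation}
Here $f_4|_{y=0}=0$, and
\[
\|(f_1,f_2,f_3)\|+\|\Lambda^{-3}f_4\|_1\le C\cR,\qquad\|Jf_5\|\le C(\|JR\|_1+\|JX\|).
\]
\end{lemm}

\begin{proof}
\textbf{Step 1: the equation for $g$.} Since $\dd\cdot u=-v_y$ and $\dd\cdot b=-g_y$, the second component of $\cA(W)w$ satisfies
\begin{equation}\label{div}
\dd\cdot(\cA(W)w)_2=-\p_y(U\cdot\dd g-B\cdot\dd v)+\mathcal C,
\end{equation}
where
\[
\mathcal C:=[\dd_i,U_j]\dd_jb_i-[\dd_i,B_j]\dd_ju_i+[\dd_i,\p_yB_i]v-[\dd_i,\p_yU_i]g .
\]
Each commutator here is $\om$ times an operator of order $0$. By \eqref{hardy},
\begin{equation}\label{Cbound}
\|\om^{-1/2}J\mathcal C\|\le C\|\om^{-1/2}w\| .
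\end{equation}
The function $G:=Lg-\cB v$ satisfies
\[
G_y=\mathcal C-\dd\cdot F_2,\qquad G|_{y=0}=\dd\cdot b_y|_{y=0}=0,\qquad G|_{y=\infty}=\Gamma w .
\]
Integrating from infinity and using \eqref{hardy}, we get $\|\om^{-1/2}J(G-\Gamma w)\|_1\le C\cR$. Since $\om\Lambda^{-3}\le J$ and $\om$ is integrable,
\begin{equation}\label{G}
\|\om^{1/2}\Lambda^{-3}G\|_1\le C\cR .
\end{equation}

\textbf{Step 2: the cancellation.} For a function $c$ we have
\[
L(c\xi)=-cv-2c_y\xi_y+\mathcal E_c\xi,\qquad\mathcal E_c:=c_t-c_{yy}+U_i[\dd_i,c].
\]
Take $c=U_y$ and $c=B_y$, and subtract from the equations for $u$ and $b$. The terms containing $v$ cancel, which gives the first two lines of
\begin{equation}\label{exact}
\begin{aligned}
Lp-\cB q&=B_yr+F_1+2U_{yy}\xi_y-\mathcal E_{U_y}\xi+[\cB,B_y]\xi,\\
Lq-\cB p&=U_yr+F_2+2B_{yy}\xi_y-\mathcal E_{B_y}\xi+[\cB,U_y]\xi,\\
L\xi_y&=\dd\cdot p+[\dd_i,\p_yU_i]\xi,\\
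Lr&=-2B_y\cdot\dd\xi_y+G+(B_t-B_{yy})\cdot\dd\xi+[U\cdot\dd,\cB]\xi,\\
\cB\xi_y&=\dd\cdot q+r_y+[\dd_i,\p_yB_i]\xi .
\end{aligned}
\end{equation}
The third and fourth lines follow by applying $\p_y$ and $\cB$ to $L\xi=-v$. The fifth is the $y$-derivative of the definition of $r$.

In all lines but the fourth, the operators acting on $\xi$ on the right are $\om$ times operators of order $0$. In the fourth line,
\[
[U\cdot\dd,\cB]=U_i[\dd_i,B_j]\dd_j-B_j[\dd_j,U_i]\dd_i .
\]
So the operators acting on $\xi$ there, and their $y$-derivatives, have order $3$ with respect to $\Lambda$. Multiply the first two lines by $\om^{-1/2}$ and the others by $\om^{1/2}$. The equations and bounds follow from \eqref{back}, \eqref{G} and \eqref{hardy}.

On the wall $\xi=v=g=G=0$, and hence $\xi_{yy}=0$. Also $q_y=b_y-B_{yy}\xi-B_y\xi_y=0$ there. This gives the boundary values.
\end{proof}

\subsection{Estimates of negative order and along the magnetic field}

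Suppose that $V=(V_j)$ vanishes at $t=0$ and solves $(\p_t+Z_j\cdot\dd-\p_y^2)V_j=S_j$, with real $Z_j$ bounded in $C^7_x$. Suppose also that $V_y\cdot\overline V=0$ on $\{y=0\}$. Since $\dd$ is skew-adjoint and $[\dd,Z_j]$ is bounded, integration by parts gives
\begin{equation}\label{energy}
\frac\gamma2\|V\|^2+\|V_y\|^2\le\re\langle S,V\rangle,\qquad\text{and hence}\qquad\|V\|_1\le C\gamma^{-1/2}\|S\| .
\end{equation}
The system \eqref{sys} has this form in the unknowns $(P+Q,P-Q,X,R)$, with speeds $U-B$, $U+B$, $U$, $U$.

\begin{lemm}\label{l-mag}
We have $\|\Lambda^{-3}(P,Q,X,R)\|_1+\|J\cB(P,Q)\|_1\le C\gamma^{-1/2}\cR$.
\end{lemm}

\begin{proof}
Let $V=\Lambda^{-3}(P+Q,P-Q,X,R)$. If $Z$ is one of the speeds and $Z^\infty$ is its limit at infinity, then
\[
[\Lambda^{-3},Z\cdot\dd]=[\Lambda^{-3},\om^{-1}(Z-Z^\infty)]\cdot\om\dd
\]
has order $-3$. After applying $\Lambda^{-3}$, the right sides of \eqref{sys} have norm at most $C\cR$. So \eqref{energy} gives $\|V\|_1\le C\gamma^{-1/2}(\cR+\|V\|_1)$, which proves the first bound.

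Next put $P^\flat:=J(\cB P+\tilde UR)$ and $Q^\flat:=J(\cB Q+\tilde BR)$. On the wall $P^\flat=0$, and $Q^\flat_y=0$ because $B_y=0$. By \eqref{sys},
\[
\|LP-J^{-1}Q^\flat\|+\|LQ-J^{-1}P^\flat\|+\|JLR\|\le C\cR .
\]
Lemma \ref{comm} with $\om_0=1$ shows that $J\cB$ and $J\cB J^{-1}-\cB$ are bounded, and that
\[
\|[L,J\cB]f\|\le C\|f\|_1,\qquad\|[L,J\tilde U]R\|+\|[L,J\tilde B]R\|\le C\|JR\|_1 .
\]
It follows that $\|LP^\flat-\cB Q^\flat\|+\|LQ^\flat-\cB P^\flat\|\le C\cR$. Applying \eqref{energy} to $P^\flat\pm Q^\flat$ gives $\|(P^\flat,Q^\flat)\|_1\le C\gamma^{-1/2}\cR$. The terms $J\tilde UR$ and $J\tilde BR$ are controlled by the first bound.
\end{proof}

We collect the bounded quantities in $\Phi$ and the small ones in $\Psi$:
\begin{align*}
\Phi&:=\big(P,Q,P_y,Q_y,X,f_1,f_2,f_3,\ \Lambda^{-3}(R,R_y,f_4,\p_yf_4)\big),\\
\Psi&:=\big(\Lambda^{-3}(P,Q,R,P_y,Q_y,R_y),\ \Lambda^{-1}X,\ J\cB(P,Q),\ \p_yJ\cB(P,Q),\ Jf_5\big).
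\end{align*}
The two lemmas and the inequality $\|\Lambda^{-1}X\|\le\|X\|^{2/3}\|\Lambda^{-3}X\|^{1/3}$ give
\begin{equation}\label{PhiPsi}
\|\Phi\|\le C\cR,\qquad\|\Psi\|\le C\gamma^{-1/6}\cR .
\end{equation}

\subsection{Hypoelliptic estimates across the magnetic field}

Fix $\om_0\in(0,1]$, a unit vector $e$ and $\rho,c_1>0$, and write $\la:=\Lambda_{\om_0}$. Let $\vartheta(k)\in\R^2$ be smooth and homogeneous of degree $0$ for $k\ne0$, with $|\vartheta|\le2\rho$ and $\vartheta(0)=0$. Define
\[
\dd^\sharp:=i\sa\,(e+\vartheta),\qquad\cT:=\operatorname{diag}(\cT_j),\qquad\cT_j:=\p_t+(Z_j^\infty+\om_0Z_j)\cdot\dd^\sharp-\p_y^2 .
\]
The $Z_j^\infty$ are real constant vectors, and the $Z_j$ are real coefficients in the sense of Appendix \ref{app}. The estimate \eqref{energy} also holds for $\cT$. We say that $\cT$ is \emph{monotone} on a set $\mathcal K$ if $8\rho\sup|\p_yZ_j|\le c_1$ for all $j$ and, with one sign common to all $j$,
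\[
\pm\,e\cdot\p_yZ_j\ge c_1\qquad\text{on }\mathcal K .
\]
For a source given in the form $S=S_0+S_1+\p_yS_2$, put
\[
[S]:=\gamma^{-1/2}\|S_0\|+\|\la^{-1}S_1\|+\|S_2\| .
\]
A \emph{coupling} $\mathsf C$ is a matrix whose entries are finite sums of operators $c\la^2$ and $c\la^{-1}\om_0\dd_i$, with coefficients $c$. In the next lemma the coupling need not be small.

\begin{lemm}\label{l-int}
Let $V$ be defined on $(0,T)\times\T^2\times\R$, with $V|_{t=0}=0$, and let $\cT$ be monotone on the support of $V$. Suppose that $\cT V=\mathsf CV+S+\la H$. Then for $0<\nu\le1$ and $\gamma\ge\gamma(\nu)$,
\[
\|\la V\|+\|V_y\|\le C\big([S]+\nu^{1/2}\|H\|_1\big).
\]
The constant $C$ is independent of $\nu$. Both $C$ and $\gamma(\nu)$ are independent of $\om_0$.
\end{lemm}

\begin{proof}
After a reflection in $y$, we may assume that the sign is $+$. Let $\eta$ be the Fourier variable of $y$. For $K\ge1$ to be chosen, define
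\[
h(s):=\frac K{1+s^2}+\frac\nu{\nu^2+s^2},\qquad\sm:=\exp\int_0^{\eta/\la}h(s)\,ds,\qquad\sn:=\la\sqrt{h(\eta/\la)} .
\]
Then $\sm^{\pm1}\le e^{(K+1)\pi/2}$ and $\p_\eta\sm=\la^{-3}\sn^2\sm$. Lemma \ref{comm}(ii) applies to $\sm$, $\sn$ and $\sn^2\sm$ with $n=0,1,2$, and with constants depending on $K$ and $\nu$. Put $Y:=\sm V$.

Choose a smooth function $\kappa\ge c_1/2$ with $\kappa(s)=s$ for $s\ge c_1$, and set $E_j:=\kappa(e\cdot\p_yZ_j)$. Then $E_jV_j=(e\cdot\p_yZ_j)V_j$. We have $\om_0\dd^\sharp=i(\la^3-1)(e+\vartheta)$. So, modulo operators of order $1$ applied to $V_j$,
\[
[\sm,\cT_j]V_j=[\sm,Z_j]\cdot\om_0\dd^\sharp V_j\equiv\p_yZ_j\cdot(e+\vartheta)\,\sn^2\sm V_j\equiv\sn\,(E_j+\p_yZ_j\cdot\vartheta)\,\sn Y_j .
\]
The real part of the inner product of the last expression with $Y_j$ is at least $\frac{c_1}4\|\sn Y_j\|^2$.

The commutator $[\sm,\mathsf C]$ has order $1$. Moreover $|\langle\mathsf CY,Y\rangle|\le C_1\|\la Y\|^2$, where $C_1$ does not depend on $K$ or $\nu$. Thus \eqref{energy} gives
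\[
\frac\gamma2\|Y\|^2+\|Y_y\|^2+\frac{c_1}4\|\sn Y\|^2\le C_1\|\la Y\|^2+C_{K,\nu}\|Y\|\|\la Y\|+|\langle\sm(S+\la H),Y\rangle| .
\]
Fix $K$ so large that $\frac{s^2}2+\frac{c_1K}{8(1+s^2)}\ge C_1+1$ for all real $s$. By Plancherel's theorem,
\[
\tfrac12\|Y_y\|^2+\tfrac{c_1}8\|\sn Y\|^2\ge(C_1+1)\|\la Y\|^2 .
\]
For $\gamma\ge\gamma(\nu)$ we obtain
\[
D^2:=\gamma\|Y\|^2+\|Y_y\|^2+\|\la Y\|^2+\|\sn Y\|^2\le C|\langle\sm(S+\la H),Y\rangle| .
\]
The term with $S$ is at most $C[S]D$. For the term with $H$ we use
\[
\frac{\la^2}{1+\eta^2}\le\nu(\sn^2+\gamma)\qquad\text{if }\gamma\ge\nu^{-3}.
\]
For $\nu\la\ge1$ this follows from the second term of $h$, and otherwise from $\la^2\le\nu^{-2}$. So that term is at most $C\nu^{1/2}\|H\|_1D$. Since $\sm^{-1}$ is bounded uniformly in $\nu$, the lemma follows.
\end{proof}

From now on, $\zeta$ is a fixed smooth function with $0\le\zeta\le1$, $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$.

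\begin{lemm}\label{l-wall}
Let $\om_0=1$. Let $V$ be defined on $(0,T)\times\Omega$ and supported in $\{|x-x_0|\le\rho,\ y\le\rho\}$. Assume that $V|_{t=0}=0$, that $V_y\cdot\overline V=0$ on $\{y=0\}$, and that $\cT$ is monotone on $\{|x-x_0|\le2\rho,\ 0\le y\le\rho\}$. If $\cT V=S$ and $S_2$ vanishes near $y=0$, then
\[
\|\la V\|+\|V_y\|\le C[S].
\]
\end{lemm}

\begin{proof}
For $K\ge1$ let $\Theta:=\zeta(\la y/K)$. Lemma \ref{comm}(i) applies to $\Theta$ with $n=0$, uniformly in $y$ and $K$, and $|\p_y^j\Theta|\le C(\la/K)^j$. Let $\tilde\chi(x)$ equal $1$ for $|x-x_0|\le\rho$ and vanish for $|x-x_0|\ge2\rho$. Extend $\tilde V:=\tilde\chi\Theta V$ by zero to $y<0$. Then
\[
\cT\tilde V=\tilde\chi\Theta(S_0+S_1)+\p_y(\tilde\chi\Theta S_2)-\tilde\chi\big(\Theta_yS_2+2\Theta_yV_y+\Theta_{yy}V\big)+O(V).
\]
Also $\tilde V-\Theta V=[\tilde\chi,\Theta]V$, and this commutator has order $-3$. Lemma \ref{l-int} with $\mathsf C=0$ and $H=0$ gives
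\[
\|\la\Theta V\|\le C\big([S]+\|V\|_1+K^{-2}\|\la V\|\big).
\]
For each Fourier mode in $x$ we use
\[
\|f\|_{L^2(0,d)}\le\|f\|_{L^2(d,2d)}+d\|f'\|_{L^2(0,2d)},\qquad d=2K/\la .
\]
This gives $\|\la V\|\le2\|\la\Theta V\|+2K\|V_y\|$. Fixing $K$ large, we find $\|\la V\|\le C([S]+\|V\|_1)$. On the other hand, by \eqref{energy},
\[
\gamma\|V\|^2+\|V_y\|^2\le C[S]\big(\gamma^{1/2}\|V\|+\|\la V\|+\|V_y\|\big).
\]
These two inequalities prove the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{main}}

\textbf{Step 1: localization.} For a unit vector $e$ and any $a\in\R^2$,
\[
B\wedge a=(e\cdot B)(e\wedge a)-(e\wedge B)(e\cdot a).
\]
So \eqref{adm} implies
\[
c_0\om\le|e\wedge B|\,\big(|e\cdot U_y|-|e\cdot B_y|\big)+C\om|e\cdot B| .
\]
Hence there is $c_1>0$ such that, at each point and for each $e$, either $|e\cdot B|\ge2c_1$ or $|e\cdot U_y|-|e\cdot B_y|\ge2c_1\om$.

Fix $\rho$ small, depending only on $M,c_0,w_\infty$, and set $T_1:=\rho$. Given $(x_0,y_0)$ and $e$, put
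\[
\om_0:=\om(y_0),\qquad\mathcal K:=[0,T]\times\{|x-x_0|\le2\rho,\ |y-y_0|\le2\rho,\ y\ge0\}.
\]
By Lipschitz continuity, one of the following holds on all of $\mathcal K$:
\[
\text{(a)}\quad|e\cdot B|\ge c_1,\qquad\qquad\text{(b)}\quad\pm e\cdot U_y-|e\cdot B_y|\ge c_1\om_0\quad\text{with a fixed sign}.
\]

Take a partition of unity $\sum\chi=1$ on $\overline\Omega$, with bounded overlap and uniformly bounded derivatives. Each $\chi$ is supported in a set $\{|x-x_0|\le\rho,\ |y-y_0|\le\rho\}$. We arrange that those $\chi$ which do not vanish on $\{y<\rho/4\}$ have $y_0=0$ and are independent of $y$ there.

Take also a finite smooth partition $\sum\vp=1$ of $\R^2\setminus\{0\}$, homogeneous of degree $0$. Each $\vp$ is supported in a cone $|k/|k|-e|\le\rho$, and we set $\vp(0)=0$. We regard $\vp$ as a multiplier. Choose $\vartheta$ equal to $k/|k|-e$ on the cone, so that $\dd\vp=\dd^\sharp\vp$.

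Now fix a pair $(\chi,\vp)$. Let $\|\cdot\|_\Sigma$ be the norm restricted to the slab $\Sigma:=\{|y-y_0|\le\rho\}$. On $\Sigma$ the multipliers $\Lambda$ and $\la=\Lambda_{\om_0}$ are comparable.

\medskip
\textbf{Step 2: case (a).} We have $J\dd^\sharp=i(1-J)(e+\vartheta)$. By Lemma \ref{comm}, on $\Sigma$,
\[
\chi\vp J\cB f=iB\cdot(e+\vartheta)(\chi\vp f)+O(Jf).
\]
We may assume that $4\rho\sup|B|\le c_1$. Then
\begin{equation}\label{ell}
\|\chi\vp f\|\le C\|\chi\vp J\cB f\|+C\|Jf\|_\Sigma .
\end{equation}
This first gives $\|\chi\vp(P,Q)\|\le C\|\Psi\|_\Sigma$. Next,
\[
J\cB P_y=\p_y(J\cB P)-JB_y\cdot\dd P,\qquad\chi\vp JB_y\cdot\dd P=O(\chi\vp P)+O(JP),
\]
and the same holds for $Q$. By \eqref{constr}, $\chi\vp J\cB X=O(\chi\vp Q)+O(JQ)+O(Jf_5)$. Using \eqref{ell} again, we get
\begin{equation}\label{casea}
\|\chi\vp(P,Q,P_y,Q_y,X)\|\le C\|\Psi\|_\Sigma .
\end{equation}

\textbf{Step 3: case (b).} Let $0<\delta<\rho/8$. We split $\chi$ into two pieces $\chi'$, each with its own parameter $\sigma$:
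\[
\text{interior: }\ \chi'=\chi\,\zeta(y/\delta),\ \ \sigma=1;\qquad\text{wall: }\ \chi'=\chi\,(1-\zeta(y/\delta)),\ \ \sigma=\delta^{1/3}.
\]
For either piece, set
\[
V=(V_+,V_-,V_3,V_4):=\chi'\vp\,\big(P+Q,\ P-Q,\ \sigma\la^{-1}X,\ \sigma^{-1}\la^{-2}R\big).
\]
Write the speeds $U-B$, $U+B$, $U$, $U$ as $Z_j^\infty+\om_0Z_j$. Extend the $Z_j$, and the coefficients below, across $y=0$, and cut them off outside $|y-y_0|\le1$. Their bounds do not depend on $y_0$ or $\rho$. By (b), $\cT$ is monotone on $\mathcal K$ if $\rho$ is small.

To derive the equation for $V$, apply $\vp$ and the powers of $\la$ to \eqref{sys}, replace $\dd$ by $\dd^\sharp$ on the left, and multiply by $\chi'$. The result is $\cT V=\mathsf CV+S+\la H$, where
\begin{align*}
(\mathsf CV)_\pm&=\sigma(\tilde B\pm\tilde U)\la^2V_4,&(\mathsf CV)_3&=\tfrac12\sigma\om\la^{-1}\dd\cdot(V_++V_-),\\
(\mathsf CV)_4&=-2\sigma^{-2}B_y\cdot\la^{-1}\dd V_3,&H&=\big(0,0,0,\sigma^{-1}\la^{-1}\chi'\vp\la^{-2}f_4\big).
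\end{align*}
By Lemma \ref{comm}, the remainder $S$ consists of the following terms.
\begin{itemize}
\item In the equations for $V_\pm$, there are operators of order $0$ applied to $P,Q,P_y,Q_y,f_1,f_2$, and of order $-3$ applied to $R$. We put these in $S_0$.
\item In the equation for $V_3$, there are operators of order at most $0$ applied to $P,X,f_3$, which we put in $S_0$. There is also $\p_yS_2$, with $S_2=-\sigma(2\p_y\chi'+a_1\chi')\vp\la^{-1}X$. This $S_2$ vanishes near the wall.
\item In the equation for $V_4$, there is an operator of order $-2$ applied to $X$, which we put in $S_0$. There are also operators of order $-2$ applied to $R$ and $R_y$, which we put in $S_1$.
\end{itemize}
Therefore
\begin{equation}\label{Sbound}
[S]\le C_\delta\big(\gamma^{-1/2}\|\Phi\|_\Sigma+\|\Psi\|_\Sigma\big).
\end{equation}

For the interior piece, $\|H\|_1\le C_\delta\|\Phi\|_\Sigma$. Lemma \ref{l-int} gives
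\[
\|\la V\|+\|V_y\|\le C[S]+C_\delta\nu^{1/2}\|\Phi\|_\Sigma .
\]

The wall piece is supported in $y\le2\delta$. There $B_y$ and its $x$-derivatives are bounded by $C\delta$. Since $f_4$ vanishes on the wall, Poincar\'e's inequality applies to it. So, with $C$ independent of $\delta$,
\[
\|\la^{-1}\mathsf CV\|\le C(\sigma+\delta\sigma^{-2})\|\la V\|=2C\delta^{1/3}\|\la V\|,\qquad\|H\|\le C\delta^{2/3}\|\Phi\|_\Sigma .
\]
The cutoff $\chi'$ is independent of $y$ near the wall, so $V_y\cdot\overline V=0$ there. Apply Lemma \ref{l-wall} with $\mathsf CV+\la H$ added to $S_1$. For small $\delta$ the coupling is absorbed, and
\[
\|\la V\|+\|V_y\|\le C[S]+C\delta^{2/3}\|\Phi\|_\Sigma .
\]

For both pieces, $\chi'\vp X=\sigma^{-1}\la V_3+O(\la^{-1}X)$. Adding the two pieces and using \eqref{Sbound}, we find
\begin{equation}\label{caseb}
\|\chi\vp(P,Q)\|_1+\|\chi\vp X\|\le\big(C\delta^{1/3}+C_\delta\nu^{1/2}+C_\delta\gamma^{-1/2}\big)\|\Phi\|_\Sigma+C_\delta\|\Psi\|_\Sigma .
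\end{equation}

\textbf{Step 4: summation.} The constants in \eqref{casea} and \eqref{caseb} are the same for all pairs, and the slabs have bounded overlap. The mode $k=0$ is controlled by $\Psi$. We sum the squares, first for $(P,Q,X)$ and then for $(P_y,Q_y)$. In the second sum we use $\chi\vp P_y=\p_y(\chi\vp P)-\chi_y\vp P$. With \eqref{PhiPsi} this gives
\[
\cN\le\big(C\delta^{1/3}+C_\delta\nu^{1/2}+C_\delta\gamma^{-1/6}\big)\big(\cN+\|\om^{-1/2}F\|+\|\Gamma w\|\big).
\]
Choose $\delta$ small, then $\nu$ small, and then $\gamma_0$ large. The first factor becomes as small as we wish, and \eqref{LE} follows from \eqref{back}.\qed

\section{Existence and uniqueness for the original MHD boundary layer equations}\label{s4}

\subsection{Local-in-time existence}

\textbf{Step 1: a form of the equations which preserves \eqref{infty}.} Write $\bar W:=W-w_\infty$ and $\mathcal L:=\p_t+\cA(w_\infty)-\p_y^2$. Fix $\theta\in C_c^\infty(0,1)$ with $\int\theta=1$. Let $\mathbb Q$ be the orthogonal projection onto gradients on $\T^2$. For $F=(F_1,F_2)$ define
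\[
\cM F:=-\int_0^\infty\nabla\cdot F_2\,dy,\qquad\Pi F:=\Big(F_1,\ F_2-\theta\,\mathbb Q\int_0^\infty F_2\,dy\Big),\qquad\tilde\cP:=\mathcal L+\Pi\cA(\bar W).
\]
The operator $\Pi$ is bounded on each $H^j_\om$, and $\Pi F=F$ if $\cM F=0$. A subscript $N$ will mean that $\nabla$ is replaced by $\dd$. With or without this subscript, $\cM\Pi=0$. If $b_y|_{y=0}=0$, we also have
\begin{equation}\label{GM}
\Gamma w=\cM\mathcal Lw=\cM\tilde\cP w .
\end{equation}

Integrating \eqref{div} in $y$, with $\bar W$ in place of $W$, gives $\cM_N\cA_N(\bar W)w=-\int_0^\infty\mathcal C\,dy$. Since $\sa\ge1$ for $k\ne0$, \eqref{Cbound} shows that $\cP_N-\tilde\cP_N=(1-\Pi)\cA_N(\bar W)$ is bounded on $L^2_\om$, uniformly in $N$. This term can be absorbed in \eqref{LE}. After enlarging $\gamma_0$,
\begin{equation}\label{LE2}
\|\om^{-1/2}w\|_1\le\ve\big(\|\om^{-1/2}\tilde\cP_Nw\|+\|\cM_N\tilde\cP_Nw\|\big),\qquad w\in\mathcal D .
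\end{equation}
If in addition $w\in H^2_\om$, we may let $N\to\infty$, using \eqref{GM}. So \eqref{LE2} then holds without subscripts.

For $\bar w=(\bar u,\bar b)=w-w_\infty$, the second component of $\cA(\bar w)\bar w$ equals
\[
\p_{x_j}(\bar u_j\bar b-\bar b_j\bar u)+\p_y(v\bar b-g\bar u).
\]
The first term is divergence free, and the second has zero integral in $y$. Thus $\cM\cA(\bar w)\bar w=0$, and \eqref{MHD} is equivalent to
\begin{equation}\label{proj}
\mathcal L\bar w+\Pi\cA(\bar w)\bar w=0 .
\end{equation}

\textbf{Step 2: the iteration.} By induction, $w^{[j]}\in W^{3m+2-2j,\infty}_\om$ for $1\le j\le m$. Put
\[
w^a:=\sum_{j=0}^m\frac{t^j}{j!}w^{[j]},\qquad F^a:=-\mathcal L\bar w^a-\cA(\bar w^a)\bar w^a .
\]
The function $w^a$ satisfies the boundary conditions, and $\p_t^jF^a|_{t=0}=0$ for $j<m$. Moreover $\cM F^a=-\Gamma\bar w^a$. After extension by zero to $t<0$, we therefore have $F^a\in W^{m,\infty}_\om$ and $\cM F^a\in H^m_{t,x}$. We use Sobolev inequalities on the time interval $(T-1,T)$, so that their constants are independent of $T\le1$.

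Let $\mathbb B$ be the set of real $z$ which vanish for $t<0$, satisfy the conditions on $\{y=0\}$, and obey
\[
\|z\|_{\cX^m}\le1,\qquad\|z\|_{W^{10,\infty}_\om}\le1
\]
on that interval. By weak compactness, $\mathbb B$ is complete for the $\cX^0$ norm. For $z\in\mathbb B$, the background $W:=w^a+z$ satisfies the first two conditions of \eqref{adm} with a fixed $M$. The function $\om^{-1}(|B\wedge U_y|-|B\wedge B_y|)$ is uniformly Lipschitz in $t$. So by \eqref{cond}, the third condition holds for small $T$. We look for $z'\in\mathcal D$ with
\begin{equation}\label{iter}
\mathcal Lz'+\Pi\cA(\bar W)z'=F:=F^a-\Pi\cA(z)\bar w^a .
\end{equation}
Here $\|F\|_{H^m_\om}\le C$ and $\cM F=\cM F^a$. If $z'=z$, then $w^a+z$ solves \eqref{proj}.

\medskip
\textbf{Step 3: tangential derivatives.} The equation $\tilde\cP_Nz_N=F$ is a bounded perturbation of the heat equation, so it has a unique solution $z_N\in\mathcal D$. Let $\p^\alpha$ be a derivative in $(t,x)$ with $|\alpha|\le m$. By difference quotients and induction on $|\alpha|$, we have $\p^\alpha z_N\in\mathcal D$ and
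\[
\tilde\cP_N\p^\alpha z_N=\p^\alpha F-\Pi\sum_{0<\beta\le\alpha}\binom\alpha\beta\cA_N(\p^\beta\bar W)\p^{\alpha-\beta}z_N .
\]
For fixed $(t,x)$, \eqref{hardy} gives
\begin{equation}\label{prod}
\|\cA_N(\bar W)w\|_{L^2_\om(\R^+)}\le C\|\bar W\|_{H^1_\om(\R^+)}\|\dd w\|_{L^2_\om(\R^+)} .
\end{equation}
If $|\beta|\le m-2$, we put the first factor in $L^\infty_{t,x}$, using $H^2_{t,x}\subset L^\infty_{t,x}$. Otherwise $|\alpha-\beta|\le1$, and we put the second factor there. So the sum is bounded in $L^2_\om$ by $CE(z_N)$, where
\[
E(z):=\sum_{|\alpha|\le m}\|\p^\alpha z\|_{\cX^0}.
\]
Also $\cM_N\tilde\cP_N\p^\alpha z_N=\p^\alpha\cM_NF^a$ is bounded in $L^2_{t,x}$, uniformly in $N$.

Take $\gamma=\gamma_0(\ve)$ and $T\le1/\gamma$, so that $e^{-\gamma t}$ is comparable to $1$. Then \eqref{LE2} gives $E(z_N)\le C\ve(1+E(z_N))$. For small $\ve$, a weak limit $z'$ of the $z_N$ solves \eqref{iter} and satisfies $E(z')\le C\ve$.

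\medskip
\textbf{Step 4: normal derivatives.} The equation reads
\[
z'_{yy}=z'_t+\cA(w_\infty)z'+\Pi\cA(\bar W)z'-F .
\]
The right side contains no $y$-derivative of $z'$. By induction on the number of $y$-derivatives and the Sobolev product inequality, $z'\in\cX^m$ and
\[
\|z'_{yy}\|_{H^{m-1}_\om}\le C\big(\|z'\|_{H^m_\om}+\|F\|_{H^{m-1}_\om}\big).
\]
A function vanishing for $t<0$ satisfies $\|f\|_{H^{m-1}_\om}\le CT\|f\|_{H^m_\om}$. Apply this to $F$ and $z'_y$, and note that $\|z'\|_{H^m_\om}\le CE(z')+C\|z'_y\|_{H^{m-1}_\om}$. We get
\[
\|z'\|_{\cX^m}\le CE(z')+C\|z'_{yy}\|_{H^{m-1}_\om}\le C\ve+CT(1+\|z'\|_{\cX^m}).
\]
Hence $\|z'\|_{\cX^m}\le1$ if $\ve$, and then $T$, are small.

\medskip
\textbf{Step 5: weighted $L^\infty$ estimates.} Since $m\ge14$, the function $\om^{-1/2}z'$ is bounded in $W^{11,\infty}$. Let $D^\alpha$ be a derivative in $(t,x,y)$ with $|\alpha|\le10$. Then $|D^\alpha z'|\le CT$, which suffices for $y\le2$.

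Write $z'=(u',b')$ and $f_\pm:=\zeta(y)D^\alpha(u'\pm b')$. For $y\ge1$ the operator $\Pi$ does not change its argument. So on $\T^2\times\R$,
\[
\big(\p_t+(u_\infty\mp b_\infty)\cdot\nabla-\p_y^2\big)f_\pm=h_0+\p_yh_1,\qquad|h_0|+|h_1|\le Ce^{-y}.
\]
Indeed, each term of $D^\alpha(\cA(\bar W)z'+\cA(z)\bar w^a)$ is a bounded factor times a derivative of $\bar W$ or $z$. That derivative has order at most $10$, except for $\p_yD^\alpha\bar W$ and $\p_yD^\alpha z$. In those terms we move $\p_y$ outside the product. The commutators with $\zeta$ are bounded and supported in $1\le y\le2$.

Duhamel's formula with the heat kernel in $y$ now gives $|f_\pm|\le CT^{1/2}e^{-y}$. Hence $\|z'\|_{W^{10,\infty}_\om}\le CT^{1/2}$, and $z'\in\mathbb B$ for small $T$.

\medskip
\textbf{Step 6: contraction.} For $z_1,z_2\in\mathbb B$,
\[
\big(\mathcal L+\Pi\cA(\bar w^a+z_1)\big)(z_1'-z_2')=-\Pi\cA(z_1-z_2)(\bar w^a+z_2').
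\]
The right side is annihilated by $\cM$. By \eqref{LE2} and \eqref{prod},
\[
\|z_1'-z_2'\|_{\cX^0}\le C\ve\|z_1-z_2\|_{\cX^0}.
\]
So for small $\ve$ the map $z\mapsto z'$ is well defined and has a fixed point $z\in\mathbb B$. Then $w=w^a+z$ is the solution required in Theorem \ref{thm1}.

\subsection{Uniqueness and stability}

Let $\tilde w$ be another solution. Put $d_0:=w_0-\tilde w(0)$ and $d:=w-\tilde w-d_0\in\mathcal D\cap H^2_\om$. Take $W=w$. By \eqref{proj},
\[
\tilde\cP d=-\Pi\cA(d+d_0)(\tilde w-w_\infty)-\tilde\cP d_0,\qquad\cM\tilde\cP d=-\Gamma d_0 .
\]
Then \eqref{LE2} and \eqref{prod} give
\[
\|\om^{-1/2}d\|_1\le C\ve\big(\|\om^{-1/2}d\|_1+\|d_0\|_{H^2_\om}\big).
\]
Taking $\ve$ small and $\gamma=\gamma_0(\ve)$ proves \eqref{stab}. This completes the proof of Theorem \ref{thm1}.\qed

\section{Linear ill-posedness under the opposite inequality}\label{s5}

We first choose the direction of $k$. Let $\varpi(y)$ be the angle of $B(0,y)$ modulo $\pi$. By assumption, $\varpi'(y_*)\ne0$. The critical values of $\varpi$ include $\varpi(0)$. Together with $\varpi(\infty)$ they form a closed set, which has measure zero by Sard's theorem. So we can choose $y_1$ near $y_*$ such that $\varpi(y_1)$ lies outside this set and $B(0,y_1)$ is orthogonal to a unit vector $e$ of rational direction. We take wave vectors in $\mathbb Z^2$ of the form $ke$, with $k=\la^3>0$.

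The $e$-components of the perturbation solve a closed system. \emph{In this section $U,B,u,b,p,q$ denote $e$-components, and $\la$ is a number.} For small $t$, the function $B(t,\cdot)$ has finitely many zeros $y_1(t),\dots,y_l(t)$. They are positive and simple, and $|B|\ge c\min(1,\min_j|y-y_j(t)|)$. Put
\[
\alpha_j:=U_y(0,y_j(0)),\qquad\beta_j:=B_y(0,y_j(0)).
\]
The assumption of Theorem \ref{thm2} gives $|\alpha_1|<|\beta_1|$.

Let $\xi$ be a bounded solution of $L\xi=-v$ with $\xi|_{y=0}=0$, now with a nonzero initial value. Since $W$ is a shear flow, $G$ and all terms containing $\xi$ without a $y$-derivative vanish on the right of \eqref{exact}. Set
\[
\tau=\la^2t,\quad Y=\la y,\quad\sU=\la U,\quad\sB=\la B,\quad V=(p,q,\la^{-1}\xi_y,\la^{-2}r).
\]
With $\sL:=\p_\tau+i\sU-\p_Y^2$, we obtain
\begin{equation}\label{inner}
\left\{\begin{aligned}
&\sL V_1-i\sB V_2=\sB_YV_4+2\sU_{YY}V_3,&&\quad\sL V_3=iV_1,\\
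&\sL V_2-i\sB V_1=\sU_YV_4+2\sB_{YY}V_3,&&\quad\sL V_4=-2i\sB_YV_3 .
\end{aligned}\right.
\end{equation}
At $Y=0$ we have $V_1=V_4=\p_YV_2=\p_YV_3=0$. The last line of \eqref{exact} becomes
\begin{equation}\label{c2}
V_2=\sB V_3+i\p_YV_4 .
\end{equation}
Below, \eqref{inner} is studied for all $L^2$ data, without imposing \eqref{c2}. The norm $\|\cdot\|$ is now that of $L^2(dY)$.

The \emph{$j$-th model} is \eqref{inner} on $\R$ with $\sU=\alpha_jY$ and $\sB=\beta_jY$. Its unbounded terms are pointwise skew-Hermitian. Truncating them gives existence in $L^\infty_\tau L^2\cap L^2_\tau H^1$, and an energy estimate with cutoffs gives uniqueness. Let $\cS(\tau)$ be the direct sum of the $l$ model semigroups, acting on $\mathcal H:=L^2(\R;\mathbb C^4)^l$.

\subsection{A growing mode of the model}

\begin{lemm}\label{l-mode}
The first model has a solution $e^{\sigma\tau}V^*(Y)$, where $\sigma>0$ and $V^*\ne0$ is a Schwartz function satisfying \eqref{c2}.
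\end{lemm}

\begin{proof}
By scaling and a change of sign, we may assume $\beta_1=1$. Put $\alpha:=\alpha_1$ and $\delta:=1-\alpha^2>0$.

\textbf{Step 1: shooting.} For $\sigma\ge0$ let $Z$ solve
\[
\delta Z'=(\sigma+\eta^2)(\sigma/\delta+\eta Z)^2-1,\qquad Z(0)=0 .
\]
Then $Q:=\sigma\eta/\delta+\eta^2Z$ is odd and analytic, and
\begin{equation}\label{ric}
\delta Q'=2\delta Q/\eta+(\sigma+\eta^2)(Q^2-1).
\end{equation}
If $\sigma>0$, then $0<Q<1$ for small $\eta>0$. For $\eta>0$ we have $Q'<0$ where $Q=0$, and $Q'>0$ where $Q=1$. So the sets of $\sigma>0$ for which $Q$ first leaves $(0,1)$ through $0$, and through $1$, are open and disjoint.

The first set contains all small $\sigma$, because $Z'(0)<0$ when $\sigma=0$. The second contains all $\sigma$ with $\sigma^3>\delta^2$, because then $Z\ge0$ and $Q\ge\sigma\eta/\delta$ for $\eta\ge0$. By connectedness, there is $\sigma>0$ with $0<Q<1$ on $(0,\infty)$. For this $\sigma$ we have $Q\ge(1+|\alpha|)/2$ for large $\eta$, since otherwise \eqref{ric} would drive $Q$ to $0$.

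\textbf{Step 2: the mode.} Define
\[
A:=\exp\Big(-\frac1\delta\int_0^\eta(\sigma+s^2)(Q(s)+\alpha)\,ds\Big),\qquad\hat\phi:=\frac{(Q+\alpha)A}{\eta^2},\qquad\hat\psi:=\frac{(1+\alpha Q)A}{\eta^2}.
\]
These functions and their derivatives decay rapidly as $\eta\to\pm\infty$. By \eqref{ric},
\[
(\sigma+\eta^2)\hat\psi=(\alpha\hat\psi-\hat\phi)',\qquad(\sigma+\eta^2)\eta^2\hat\phi=\big(\eta^2(\alpha\hat\phi-\hat\psi)\big)' .
\]
Let $(\phi,\psi)(Y):=\int e^{iY\eta}(\hat\phi,\hat\psi)\,d\eta$, where the contour is the real line indented below $0$. With $\ell:=\sigma+i\alpha Y-\p_Y^2$,
\[
\ell\psi=iY\phi,\qquad\ell\phi''=iY\psi'' .
\]
Integration by parts shows that $\phi,\psi$ and their derivatives decay rapidly as $Y\to-\infty$. Differentiate the first equation and integrate the second from $-\infty$. We find that $(u,b,v,g)=e^{\sigma\tau}(\phi',\psi',-i\phi,-i\psi)$ solves the linearized equations with $U=\alpha Y$, $B=Y$ and $k=1$.

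Now move the contour above $0$. This shows that as $Y\to+\infty$, $\phi$ and $\psi$ equal affine functions $\phi_+$ and $\psi_+$ up to rapidly decaying terms. The double pole of $\hat\psi$ gives $\psi_+\ne0$. From $\ell\psi_+=iY\phi_+$ we get $\psi_+=aY$ and $i\phi_+=a(\sigma+i\alpha Y)$ for some $a\ne0$.

The operator $\ell$ is invertible on the Schwartz class, with
\[
\widehat{\ell^{-1}f}(\eta)=\int_0^\infty e^{-\sigma s-\int_0^s(\eta+\alpha s')^2ds'}\hat f(\eta+\alpha s)\,ds .
\]
So $\xi:=a\zeta+\ell^{-1}(i\phi-a\ell\zeta)$ solves $\ell\xi=i\phi$. Then
\[
V^*:=\big(\phi'-\alpha\xi,\ \psi'-\xi,\ \xi',\ -i(\psi-Y\xi)\big)
\]
is a Schwartz function with the required properties. It is nonzero because $\int\xi'=a$.
\end{proof}

\subsection{Comparison with the model}

\begin{lemm}\label{l-loc}
For each $\ve>0$ there are $C_\ve$ and $K_\ve$ such that, for large $\la$, the solutions of \eqref{inner} satisfy
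\[
\|V(\tau_0+\tau)\|^2\le C_\ve^2e^{2\ve\tau}\Big(\|V(\tau_0)\|^2+\int_{\tau_0}^{\tau_0+\tau}\!\!\int_{|\sB|\le K_\ve}|V|^2\,dY\,d\tau'\Big).
\]
The same holds for the models.
\end{lemm}

\begin{proof}
Let $h(s):=s/(1+s^2)$, and let $\tilde V$ be $V$ with $V_3$ replaced by $\tilde V_3:=V_3-h(\sB)V_2$. The boundary conditions are unchanged. Since $\sB_\tau=\sB_{YY}$,
\[
\sL\tilde V_3=\frac{iV_1}{1+\sB^2}-h(\sB)(\sU_YV_4+2\sB_{YY}V_3)+2h'(\sB)\sB_Y\p_YV_2+h''(\sB)\sB_Y^2V_2 .
\]
The functions $\sU_Y,\sB_Y$ are bounded, and $|\sU_{YY}|+|\sB_{YY}|\le C/\la$. So the right sides of the equations for $V_1,V_2,\tilde V_3,V_4$ are $\sB_YV_4$, $\sU_YV_4$, $0$ and $-2i\sB_Y\tilde V_3$, up to errors bounded by
\[
C\mu\,(|\tilde V|+|\tilde V_Y|),\qquad\mu:=(1+|\sB|)^{-1}+\la^{-1}.
\]
For the models the term $\la^{-1}$ is absent. For $K\ge1$ put
\[
\mathcal E:=\|V_1\|^2+\|V_2\|^2+K^2\|V_4\|^2+K^4\|\tilde V_3\|^2 .
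\]
Absorbing $\tilde V_Y$ by the diffusion, we get $\mathcal E'\le CK^{-1}\mathcal E+C_K\|\mu V\|^2$. Choose $K$ with $CK^{-1}\le\ve$. If $K_\ve$ and $\la$ are large, the part of the last term on $\{|\sB|>K_\ve\}$ is at most $\ve\mathcal E$. Gronwall's lemma concludes.
\end{proof}

Cut $\R^+$ into fixed intervals $I_j$, each containing $y_j(0)$ in its interior. Define an isometry $\iota_t:L^2(\R^+;\mathbb C^4)\to\mathcal H$ by
\[
(\iota_tV)_j(Y):=e^{ik\int_0^tU(s,y_j(s))ds}\,(\mathbf 1_{\la I_j}V)(Y+\la y_j(t)).
\]
The operator $\cS_{\la,t}(\tau)$ on $\mathcal H$ is defined as follows: apply $\iota_t^*$, solve \eqref{inner} from the original time $t$ to $t':=t+\la^{-2}\tau$, and apply $\iota_{t'}$.

\begin{lemm}\label{l-conv}
Fix $\tau>0$. Let $\la_n\to\infty$, $t_n\to0$ and $\cS_n:=\cS_{\la_n,t_n}(\tau)$.

{\rm(i)} $\cS_nV\to\cS(\tau)V$ for every $V\in\mathcal H$.

{\rm(ii)} If $V_n\rightharpoonup0$, then $\cS_nV_n\rightharpoonup0$ and $\limsup\|\cS_nV_n\|\le C_\ve e^{\ve\tau}\limsup\|V_n\|$. This also holds with $\cS(\tau)$ in place of $\cS_n$.
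\end{lemm}

\begin{proof}
The energy estimate for \eqref{inner} bounds solutions in $L^\infty_\tau L^2\cap L^2_\tau H^1$, uniformly in $n$. On bounded sets of $Y$, the equation for the $j$-th component of $\iota_tV$ has coefficients converging uniformly to those of the $j$-th model. It also has a drift $\la_n^{-1}y_j'\p_Y$, which tends to $0$.

For (i), multiply the model solution by a cutoff at scale $|Y|\sim K$. The product solves the $n$-th system with an error whose $L^2_{\tau,Y}$ norm has upper limit at most $C/K$ as $n\to\infty$. Apply the energy estimate and let $K\to\infty$.

For (ii), the Aubin--Lions lemma shows that the solutions are precompact in $L^2_\tau L^2_{loc}\cap C_\tau H^{-1}_{loc}$. Any limit solves the models with zero data, and so vanishes. This gives the weak convergence. It also shows that the integral in Lemma \ref{l-loc} tends to $0$, since $\{|\sB|\le K_\ve\}$ lies within a bounded distance of the points $\la y_j$.
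\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

\textbf{Step 1: spectral splitting.} By Lemma \ref{l-conv}(ii), the essential norm of $\cS(\tau)$ is at most $C_\ve e^{\ve\tau}$ for every $\ve$. So $\cS(1)$ has essential spectral radius at most $1$. By the analytic Fredholm theorem, its spectrum outside the closed unit disc consists of isolated eigenvalues of finite multiplicity. By Lemma \ref{l-mode}, one of them is $e^\sigma$.

Choose $1<\varkappa<e^\sigma$ such that no spectrum lies on $\{|z|=\varkappa\}$. Let $\sP$ be the finite rank spectral projection for $\{|z|>\varkappa\}$. Fix $\ve$ with $e^\ve<\varkappa$. For a large integer $\tau_1$ we have $4C_\ve e^{\ve\tau_1}\le\varkappa^{\tau_1}$ and
\[
\|\cS(\tau_1)V\|\ge3\varkappa^{\tau_1}\|V\|\ \text{ on }\operatorname{ran}\sP,\qquad\|\cS(\tau_1)V\|\le\varkappa^{\tau_1}\|V\|\ \text{ on }\ker\sP .
\]

\textbf{Step 2: an invariant cone.} Let $\mathcal V:=\{V\in\mathcal H:\|(1-\sP)V\|\le\|\sP V\|\}$. We claim that there are $\la_0$ and $T>0$ such that, for $\la\ge\la_0$, $t\le T$ and $V\in\mathcal V$,
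\begin{equation}\label{cone}
\cS_{\la,t}(\tau_1)V\in\mathcal V,\qquad\|\sP\cS_{\la,t}(\tau_1)V\|\ge2\|\sP V\| .
\end{equation}
Suppose that this fails along $\la_n\to\infty$, $t_n\to0$ and $V_n\in\mathcal V$ with $\|\sP V_n\|=1$. Pass to a subsequence with $V_n\rightharpoonup V$. Then $V\in\mathcal V$, $\|\sP V\|=1$ and $\|V_n-V\|\le4$. Apply Lemma \ref{l-conv} to $V$ and to $V_n-V$. Since $\sP$ has finite rank,
\[
\lim\|\sP\cS_nV_n\|\ge3\varkappa^{\tau_1},\qquad\limsup\|(1-\sP)\cS_nV_n\|\le2\varkappa^{\tau_1}.
\]
So \eqref{cone} holds for large $n$, a contradiction.

\textbf{Step 3: the solutions.} At $t=0$, let $V_1,V_3,V_4$ be the corresponding components of $V^*$, cut off at a large fixed radius and translated to $\la y_1(0)$. Define $V_2$ by \eqref{c2}. For large $\la$, $\iota_0V(0)$ is close to $(V^*,0,\dots,0)\in\operatorname{ran}\sP$. So it lies in $\mathcal V$, and $\|\sP\iota_0V(0)\|\ge c$. Put
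\[
\xi(0):=\int_0^YV_3\,dY',\qquad w_k(0):=\big((V_1+U_y\xi)\,e,\ (V_2+B_y\xi)\,e\big)\big|_{t=0}.
\]
These data vanish near the wall and satisfy the stated bounds. By \eqref{c2}, $r(0)=\la^2V_4$. For fixed $k$ the linearized equations are a bounded perturbation of the heat equation in $L^2_\om$. Let $w_k$ be their solution, and put
\[
\Xi(t):=1+\sup_{s\le t}\|w_k(s)\|_{L^2_\om}.
\]
The maximum principle for $|\xi|$ gives $|\xi|\le Ck\Xi$, and hence $\|(p,q)\|_{L^2(dy)}\le Ck\Xi$. The equations $L\xi_y=ikp$ and $Lr=-2ikB_y\xi_y$ then give $\|\xi_y\|_{L^2(dy)}\le Ck^2\Xi$ and $\|r\|_{L^2(dy)}\le Ck^3\Xi$. Thus $V$ is the $L^2$ solution of \eqref{inner}, and $\|V\|\le Ck^3\Xi$.

By \eqref{cone}, $\|V(n\tau_1)\|\ge c2^n$ whenever $n\tau_1\le\la^2T$. Taking $n=\lfloor\la^2t/\tau_1\rfloor$ proves Theorem \ref{thm2}.\qed

\appendix
\section{Some weighted inequalities and commutator estimates}\label{app}

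The weight $\om$ is comparable to $e^{-y}$. Young's inequality and the Cauchy--Schwarz inequality therefore give, with norms in $L^2(\R^+)$,
\begin{equation}\label{hardy}
\Big\|\om^{1/2}\!\int_0^yf\Big\|\le C\|\om^{1/2}f\|,\qquad\Big\|\om^{-1/2}\!\int_y^\infty f\Big\|+\int_0^\infty|f|\le C\|\om^{-1/2}f\| .
\end{equation}

Let $\la=\Lambda_{\om_0}$. An operator $A$ has \emph{order $n$} if $\|\la^sAf\|_{L^2}\le C\|\la^{s+n}f\|_{L^2}$ for $|s|\le6$, uniformly in $N$, $\om_0$ and $t$. A \emph{coefficient} is a function with seven bounded derivatives in $(x,y)$, uniformly in $t$, which equals one constant outside a $y$-interval of bounded length.

\begin{lemm}\label{comm}
Let $c$ be a coefficient and $|n|\le3$. Multiplication by $c$ has order $0$. Let the multiplier $\sm(k,\eta)$ satisfy
\[
|\sm(k,\eta)-\sm(k',\eta)|\le C\la(k)^{n-3}\qquad\text{for }|k-k'|=1 .
\]

{\rm(i)} If $\sm$ is independent of $\eta$, then $[\sm,c]$ has order $n-3$. This bound, and the bound for $c$, hold for each fixed $y$ with constants proportional to $\|c(\cdot,y)\|_{W^{7,\infty}(\T^2)}$.

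{\rm(ii)} If $|\p_\eta^j\sm|\le C\la^{n-j}$ for $j\le2$, then $[\sm,c]+ic_y\,\p_\eta\sm$ has order $n-2$, and $[\sm,c]$ has order $n-1$.
\end{lemm}

\begin{proof}
Since $\sa$ is $1$-Lipschitz, $\la(k)\le(1+|k-k'|)^{1/3}\la(k')$. Summing differences along a lattice path gives
\[
|\sm(k,\eta)-\sm(k',\eta)|\le C(1+|k-k'|)^3\la(k')^{n-3}.
\]
In case (ii), Taylor's formula also gives
\[
\big|\sm(k',\eta)-\sm(k',\eta')-(\eta-\eta')\p_\eta\sm(k',\eta')\big|\le C|\eta-\eta'|^2\la(k')^{n-2}.
\]
The Fourier kernel of $[\sm,c]$ is $\hat c(k-k',\eta-\eta')\,(\sm(k,\eta)-\sm(k',\eta'))$. After inserting the powers of $\la$, each kernel in question is bounded by
\[
C(1+|k-k'|+|\eta-\eta'|)^5\,|\hat c(k-k',\eta-\eta')| .
\]
This is an integrable function of $(k-k',\eta-\eta')$, because $7>5+\frac32$. Young's inequality concludes. For fixed $y$, the same argument applies in the variable $k$ alone.
\end{proof}

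The difference condition holds for $\dd$ and $\dd^\sharp$ with $n=3$. It holds for $\la^n$ times a smooth function of $k/|k|$. It also holds for $\la^nf(\eta/\la)$ and $\la^nf(\la y)$ whenever $f(s)$ and $sf'(s)$ are bounded. The multipliers used in Section \ref{s3} are built from these.

\end{document}
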